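\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Ld}{\Lambda^{\sharp}}
\newcommand{\eps}{\varepsilon}
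\newcommand{\lto}{\longrightarrow}
\newcommand{\Hc}{\mathrm{H}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\HSpin}{HSpin}
\DeclareMathOperator{\PGO}{PGO}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Torsors without traces:\\ a counterexample to Serre's question for $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Cohomology with values in a Picard stack has trace maps, so a class
  is determined by its restrictions to field extensions of coprime
  degrees. Serre asked whether the same holds for torsors under an
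  absolutely almost simple group. We show that it fails for the split
  group of type $E_8$: there are two non-isomorphic groups of this
  type which become isomorphic over a quadratic extension and over a
  cubic one. It also fails for the split half-spin group of rank
  eight. A positive answer would force a birational commutativity
  condition, the existence of a mean, on certain anisotropic
  subgroups. We obstruct this condition by a divisor class attached to
  a butterfly, for a subgroup built from the Hurwitz quaternions.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

A guiding problem in non-abelian cohomology is to find out how much of
the functoriality of the abelian theory remains available. Change of
coefficients is treated by Aldrovandi and Noohi in~\cite{AN1,AN2},
where it is computed by butterflies. They also describe the group laws
which appear on $\Hc^1$ when the coefficient gr-stack is braided,
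symmetric, or Picard \cite[\S 7]{AN2}.

In the Picard case the coefficients come from a complex of abelian
sheaves \cite[\S 1.4]{Deligne}, and there is a second kind of
functoriality, the trace along a finite separable field extension. Its
most useful consequence can be stated without any group law: a class
is determined by its restrictions to extensions of coprime
degrees. Serre asked whether this consequence holds for an absolutely
almost simple group $J$ over a field $K$. Namely, is the map
\begin{equation*}
  \Hc^1(K,J)\lto \prod_i \Hc^1(K_i,J)
\end{equation*}
injective whenever the greatest common divisor of the degrees
$[K_i:K]$ is $1$, or more generally is prime to the torsion primes of
$J$? See \cite[\S 2.4, Question~2]{Serre}, and \cite[\S 6.1]{GP} for a
recent account. In this paper we show that the answer is negative,
even for a group which is split, simply connected, and adjoint.

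\subsection{Content of the paper}
\label{sec:content}

Our main result is the following.

\begin{theorem}
  \label{thm:main}
  Let $k$ be a field of characteristic zero and $n\geq 3$ an odd
  integer. Let $J$ be the split group of type $E_8$, or the split
  half-spin group $\HSpin_{16}$. There exist a finitely generated
  extension $K$ of $k$ and two non-isomorphic $J$-torsors over $K$
  which become isomorphic over an extension of degree $2$, and also
  over an extension of degree $n$.
\end{theorem}

Since $E_8$ is its own automorphism group, the torsors may in that case
be read as groups, or Lie algebras, of type $E_8$. The variety of
isomorphisms between them is a torsor under a group of type $E_8$ with
a zero-cycle of degree one and no rational point. Taking $n=7$ shows
that restriction to a single extension of degree prime to the torsion
primes $2,3,5$ can also fail to be injective.

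Let us place the theorem among earlier results. A torsor with a
zero-cycle of degree one is known to be trivial for connected linear
groups over number fields (Sansuc~\cite{Sansuc}). In characteristic
different from $2$ it is known for isometry groups of hermitian forms
(Bayer-Fluckiger and Lenstra~\cite{BL}), for simply connected or
adjoint classical groups (Black~\cite{Black}), and for reductive groups
with factors of types $A$, $B$, $C$ only, as well as quasi-split groups
without factors of type $E_8$ (Bhaskhar~\cite{Bhaskhar}). The last
paper relates the question to the norm principle of~\cite{BM}, which is
studied for groups attached to quadratic forms in~\cite{BCM,Scavia}.
Positive results over iterated Laurent series fields are given
in~\cite{ORS}. Counterexamples are known for homogeneous spaces which
are not torsors \cite{Florence,Parimala}, and for Totaro's variant
concerning zero-cycles of higher degree~\cite{GS}. To our knowledge,
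none was known for an absolutely almost simple group.

The proof starts from the universal torsor with a point of degree
$n$. For a group $\bG$ over a field $F$, this torsor is trivial exactly
when $\bG$ has a \emph{mean}: a rational map
\begin{equation*}
  m\colon \bG^n\dashrightarrow \bG
\end{equation*}
which is symmetric and commutes with right translations. We construct
an anisotropic form $\bG$ of the subgroup
$(\Spin_8\times\Spin_8)/(\ZZ/2)^2$ of $E_8$ which has no mean.

The obstruction is modeled on Eckmann's argument for means on
topological spaces~\cite{Eckmann}. If $m$ were a morphism, it would
pull a line bundle $L$ of order two back to
$L\boxtimes\dots\boxtimes L$. Twisting two of the variables by a
quadratic extension $D$, and freezing the others, would give a map from
the Weil restriction $R_D\bG$ to $\bG$ acting on $L$ as a norm does.
Since $m$ is only rational, its poles could destroy this
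information. We show that they do not, once line bundles are
restricted to a suitable torus $S$. The reason is that the relevant
poles split a Tits algebra of $\bG$, whereas these algebras have index
at least four along every non-principal prime divisor of $S$.

On the other hand, $\bG$ is chosen so that maps into it can be deformed
into the normalizer of a maximal torus. The existence of a norm then
becomes a congruence in the ring $\Lambda$ of Hurwitz quaternions,
\begin{equation*}
  1-a\equiv 2b(1-i) \pmod{4\Lambda},
\end{equation*}
in which $a$ is a unit and $b$ has odd norm. This congruence has no
solution.

\subsection{Organization of the paper}
\label{sec:organization}

Section~\ref{sec:recollection} collects known material on Picard groups
and on twisting by involutions. In section~\ref{sec:means} we reduce
Theorem~\ref{thm:main} to the non-existence of a mean on a
subgroup. The subgroup is constructed in section~\ref{sec:group}. In
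section~\ref{sec:class} we attach a divisor class to a rational map and
compute it for a mean. Section~\ref{sec:vanishing} shows that the same
class must vanish, and completes the proof. Section~\ref{sec:comm}
returns to commutative coefficients.

\subsection{Conventions and notations}
\label{sec:conventions}

All fields have characteristic zero, and cohomology is Galois
cohomology. Semisimple groups are connected, and torsors are right
torsors. A torus is described by its lattice $X$ of cocharacters, and
$X^\vee$ is the dual lattice. Superscripts and subscripts, as in
$X^\Delta$ and $X_\Delta$, denote invariants and coinvariants. A group
is anisotropic if it has no non-trivial cocharacter over the base
field. We use freely that rational points are dense in a connected
linear group.

$R$-equivalence on the $K$-points of a variety $W$ is the equivalence
relation generated by $g(0)\sim g(1)$, for $g\in W(K(\eps))$ regular at
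$0$ and $1$. For butterflies we follow~\cite{AN2}, and for algebras
with involution~\cite{KMRT}.

\section{Recollections on algebraic groups}
\label{sec:recollection}

\subsection{Units and Picard groups}
\label{sec:pic}

The following facts can be found in \cite[\S 6]{Sansuc}. By
Rosenlicht's lemma, a morphism between tori is the product of a
constant and a homomorphism. If $S$ is a torus with lattice $X$, on
which the Galois group acts through a finite quotient $\Delta$, then
\begin{equation}
  \label{eq:pic}
  \Pic(S)=\Hc^1(\Delta,X^\vee)
  =\Hom\bigl((X_\Delta)_{\mathrm{tors}},\QQ/\ZZ\bigr).
\end{equation}
Extension of scalars is dual to the natural map on coinvariants. In
particular $\Pic$ is additive on products of tori, is unchanged by Weil
restriction, and vanishes for permutation lattices.

If $G$ is semisimple, $\Pic(G)$ is the group of characters, defined
over the base field, of the kernel of its universal cover. Hence
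$\Pic(G^n)=\Pic(G)^n$. Every class comes from a central extension of
$G$ by $\Gm$, and is therefore invariant under translation on either
side by rational points.

\subsection{Twisting by involutions}
\label{sec:loop}

The two lemmas below belong to Bruhat--Tits theory and to the theory of
loop torsors; see \cite{Prasad,GPi}, and compare the fixed point method
of~\cite{RY}. We prove the forms which we need.

\begin{lemma}
  \label{lem:integral}
  Let $G$ be an anisotropic semisimple group over $K$. Every
  $g\in G(K(\eps))$ is regular at $\eps=0$.
\end{lemma}

\begin{proof}
  Let $\fg$ be the Lie algebra. Suppose $\Ad g$ has a pole of order
  $r>0$, and put $\varphi=\eps^r\Ad g$. For $x\in\fg$, the operator
  $\ad(\varphi x)$ is conjugate to $\eps^r\ad x$. Reducing its
  characteristic polynomial modulo $\eps$ shows that $\varphi(0)x$ is
  nilpotent. As $\varphi(0)\neq0$, the Jacobson--Morozov theorem gives
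  a non-trivial homomorphism $\SL_2\to G$, a contradiction. Thus
  $\Ad g$ is regular. So is $g$, because
  $\Ad\colon G\to\SL(\fg)\subset\End(\fg)$ is finite.
\end{proof}

Let $A=(\ZZ/2)^r$ act on $K(u_1,\dots,u_r)$ by changes of sign, with
fixed field $K(s)=K(s_1,\dots,s_r)$, where $s_l=u_l^2$. If $A$ acts on
an affine $K$-variety $W$, let $W^\natural$ be the twist of $W_{K(s)}$
by this Galois extension. Thus
\begin{equation*}
  W^\natural(K(s))=W\bigl(K(u_1,\dots,u_r)\bigr)^A ,
\end{equation*}
and $W^\natural$ contains $(W^A)_{K(s)}$.

\begin{lemma}
  \label{lem:loop}
  Let $A$ act on a semisimple $K$-group $G$, and compatibly on a
  $G$-torsor $\cP$. Assume that the identity component of $G^A$ is
  anisotropic. Then $G^\natural$ is anisotropic, and every point of
  $\cP^\natural(K(s))$ is $R$-equivalent to a point of $\cP^A(K)$.
\end{lemma}

\begin{proof}
  A proper parabolic subgroup of $G^\natural$ is an $A$-invariant
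  $K(u_1,\dots,u_r)$-point of the projective scheme of proper parabolic
  subgroups of $G$. Letting $u_1,\dots,u_r$ tend to zero in succession
  gives an $A$-stable proper parabolic subgroup over $K$. Its Levi
  subgroups over $K$ form a torsor under the group of $K$-points of its
  unipotent radical. That group has an $A$-stable filtration whose
  quotients are $\QQ$-vector spaces, so some Levi subgroup is
  $A$-stable. The sum of the coroots belonging to the unipotent radical
  is a non-trivial central cocharacter of this Levi subgroup. It is
  defined over $K$ and fixed by $A$, contrary to the assumption.

  Now let $x=x(u_1,\dots,u_r)$ be a point of $\cP^\natural(K(s))$. Then
  $\cP^\natural\simeq G^\natural$, and $x(\eps u_1,u_2,\dots,u_r)$ is a
  point of $\cP^\natural$ over $K(s)(\eps)$. By
  Lemma~\ref{lem:integral} it is regular at $\eps=0$. Its value there
  is $R$-equivalent to $x$ and independent of $u_1$. Repeating with the
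  other variables, we reach a constant invariant point, that is, an
  element of $\cP^A(K)$.
\end{proof}

\section{Means and torsors}
\label{sec:means}

In this section $\bG$ is a non-trivial semisimple group over a field
$F$, and $n\geq3$.

\subsection{The torsor of unordered tuples}
\label{sec:tuples}

\begin{definition}
  An \emph{$n$-mean} on $\bG$ is a rational map
  $m\colon\bG^n\dashrightarrow\bG$ over $F$ which is invariant under
  the symmetric group $\fS_n$ and satisfies
  \begin{equation*}
    m(g_1g,\dots,g_ng)=m(g_1,\dots,g_n)\,g .
  \end{equation*}
\end{definition}

Let $V=\bG^n/\bG\simeq\bG^{n-1}$ be the quotient by diagonal right
translation. The group $\fS_n$ acts faithfully on $V$; put
$F_n=F(V)^{\fS_n}$. The generic fiber of $\bG^n\to V$ descends to a
$\bG$-torsor $\cP_n$ over $F_n$, with function field
$F(\bG^n)^{\fS_n}$. A point of $\cP_n$ is the same as an equivariant
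map $\cP_n\to\bG$, so the $F_n$-points of $\cP_n$ correspond to the
$n$-means. The first projection $\bG^n\to\bG$ is equivariant and
$\fS_{n-1}$-invariant. Hence $\cP_n$ always has a point over the field
$F(V)^{\fS_{n-1}}$, which has degree $n$ over $F_n$.

\subsection{Extension to a larger group}
\label{sec:larger}

\begin{proposition}
  \label{prop:larger}
  Let $Z=(\ZZ/2)^r$ act on a semisimple $F$-group $\mathbf J$, and
  suppose that $\bG$ is the identity component of $\mathbf J^Z$.
  Assume that $\bG$ is anisotropic and has no $n$-mean. Then the twist
  $\mathbf J^\natural$ over $F_n(z_1,\dots,z_r)$ has a torsor without
  rational points which contains the base change of $\cP_n$.
\end{proposition}

\begin{proof}
  Let $\cP=\cP_n\wedge^{\bG}\mathbf J$, with $Z$ acting on the second
  factor. Then $\cP^Z=\cP_n\wedge^{\bG}\mathbf J^Z$ contains $\cP_n$,
  so it is enough to prove that $\cP^\natural$ has no rational point.

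  The group $\bG$ stays anisotropic over $F(V)$, since a parabolic
  subgroup could be specialized to a rational point of $V$. Thus it is
  anisotropic over $F_n$, and Lemma~\ref{lem:loop} applies. A rational
  point of $\cP^\natural$ would give an $F_n$-point of $\cP^Z$, that
  is, a symmetric equivariant rational map
  $m\colon\bG^n\dashrightarrow\mathbf J^Z$. Choose $x\in\bG^n(F)$ in
  its domain. By connectedness $m(x)^{-1}m$ takes values in $\bG$, and
  it is an $n$-mean.
\end{proof}

\section{A group built from the Hurwitz quaternions}
\label{sec:group}

\subsection{The split data}
\label{sec:lattice}

Let $\HH$ be the Hamilton quaternion algebra over $\QQ$, with reduced
trace $\Tr$, and let $\Lambda\subset\HH$ be the Hurwitz order. Put
$\pi=1+i$. The ideal $\pi\Lambda$ is two-sided, it is generated on
either side by any element of $\Lambda$ of norm $2$, and its square is
$2\Lambda$.

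For the form $\Tr(x\bar y)$, the $24$ units of $\Lambda$ are a root
system of type $D_4$, with root lattice $\Lambda$ and weight lattice
$\Ld=\pi^{-1}\Lambda$. We identify roots with coroots. Then $\Lambda$
and $\Ld$ are the cocharacter lattices of $\Spin_8$ and $\PGO^+_8$, and
the center of $\Spin_8$ is
\begin{equation*}
  \mu=\Ld/\Lambda\simeq(\ZZ/2)^2 .
\end{equation*}
Let $Q\subset\Lambda^\times$ be the quaternion group of order
eight. Left and right multiplications by elements of $Q$ belong to the
Weyl group. Indeed, the reflection in a unit $v$ is
$x\mapsto-v\bar xv$, and the product of the reflections in $av$ and $v$
is $x\mapsto ax(\bar vav)$. This gives all the maps $x\mapsto axa'$
with $a,a'\in Q$ of order four, and these generate the left and right
multiplications.

Let $G=(\Spin_8\times\Spin_8)/\mu$ be the split group over $k$, with
$\mu$ embedded diagonally. Its split maximal torus $T_0$ has lattice
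\begin{equation*}
  X=\{(x_1,x_2)\in\Ld\oplus\Ld : x_1-x_2\in\Lambda\}.
\end{equation*}
We write $p$ for the first projection $X\to\Ld$, for the corresponding
homomorphism $G\to\PGO^+_8$, and for its twists. Define elements of the
Weyl group of $G$ by
\begin{align*}
  q\cdot(x_1,x_2)&=(x_1q^{-1},x_2q^{-1})\qquad(q\in Q),\\
  \delta(x_1,x_2)&=(x_1,-x_2),\\
  w(x_1,x_2)&=(ix_1,ix_2).
\end{align*}
The element $w$ commutes with $\Gamma=Q\times\langle\delta\rangle$. We
have
\begin{equation}
  \label{eq:X}
  X^\Gamma=0,\qquad X^{\langle\delta\rangle}=\Lambda\oplus0,\qquad
  p(X)=\Ld .
\end{equation}
We also need the $\Gamma$-stable sublattice
\begin{equation*}
  X'=\{(x_1,x_2)\in\Ld\oplus\Ld : x_1-x_2\in2\Ld\}.
\end{equation*}
Since $2\Ld=\pi\Lambda$, it satisfies
\begin{equation}
  \label{eq:Xprime}
  (1-w)X\subset X'\subset X,\qquad
  p\colon X'_{\langle\delta\rangle}\xrightarrow{\ \sim\ }\Ld .
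\end{equation}

Finally, identify $T_0[2]$ with $\frac12X/X$, and let $A\subset T_0[2]$
consist of the classes of $(\xi,\xi)$ with $\xi\in\frac12\Lambda$. Thus
$A\simeq\frac12\Lambda/\Ld\simeq(\ZZ/2)^2$. It is fixed pointwise by
$\Gamma$ and by $w$, because $2\xi\in\Lambda$ and $q\equiv1$ modulo
$\pi\Lambda$ for $q\in Q$. No root of $G$ is trivial on $A$, because
$\Tr\colon\Lambda\to\ZZ$ is onto. Therefore, if $A$ acts on $G$ by
conjugation, the identity component of $G^A$ is $T_0$.

\subsection{Three twists}
\label{sec:twists}

\subsubsection*{The Galois action}

Let $N$ be the inverse image of $\Gamma$ in the normalizer of $T_0$. It
centralizes $A$, and conjugation by it preserves the coset of $T_0$
defined by $w$. Embed $N$ in some $\GL_r$ and take the generic fiber of
$\GL_r\to\GL_r/N$. This is an $N$-torsor whose associated
$\Gamma$-torsor is a field. Twist $G$ by it. The twisted coset of $w$
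is geometrically integral; let $k_0$ be its function field with one
more indeterminate $d$ adjoined. Over $k_0$ we have:
\begin{itemize}
\item a Galois extension $M/k_0$ with group $\Gamma$, and the quadratic
  extension $D=k_0(\sqrt d)$, which is linearly disjoint from $M$;
\item a form $G'$ of $G$, with a maximal torus $T$ whose lattice is the
  $\Gamma$-module $X$;
\item the constant subgroup $A\subset T$, whose centralizer $H=(G')^A$
  has identity component $T$;
\item an element $\dot w\in H(k_0)$ acting on $T$ by $w$.
\end{itemize}
We write $R_D$ for extension of scalars to $D$ followed by Weil
restriction. Let $\bar T=p(T)$ be the torus with lattice $\Ld$, and $S$
the torus with lattice $X'$. The inclusion $X'\subset X$ and the map
$1-w$ give homomorphisms
\begin{equation*}
  \rho\colon S\lto T,\qquad \theta\colon T\lto S .
\end{equation*}
Let $T$ act on $G'$ by conjugation, and on $S$ and $R_DS$ by
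translation through $\theta$. The morphism
\begin{equation}
  \label{eq:h}
  h\colon S\lto H,\qquad h(x)=\rho(x)\,\dot w,
\end{equation}
is $T$-equivariant, since
$\tau\dot w\tau^{-1}=\rho(\theta(\tau))\,\dot w$ for $\tau\in T$.

\subsubsection*{The generic $T$-torsor}

Embed $T$ in $P=R_{M/k_0}(T_M)$, whose lattice is a free
$\ZZ[\Gamma]$-module, and let $k_1=k_0(P/T)$. We twist a $T$-variety
$W$ by taking the generic fiber of $(P\times W)/T\to P/T$. Let $G''$
and $Y$ be the twists of $G'$ and $R_DS$. If we set
\begin{equation*}
  U=P\times R_DS,
\end{equation*}
then $k_1(Y)=k_0(U)^T$, and the points of $(G'')^A$ over $k_1(Y)$ are
the $T$-equivariant rational maps $U\dashrightarrow H$ over $k_0$.

\subsubsection*{The twist by $A$}

Applying section~\ref{sec:loop} to the action of $A$ on $G''$, we put
\begin{equation*}
  F=k_1(s_1,s_2),\qquad \bG=(G'')^\natural .
\end{equation*}
This is the group we shall use. It is the twist of $G$ by a $G$-torsor
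over $F$. The field $k_1$ is linearly disjoint from $M$, so $T_{k_1}$
is anisotropic, and so is $\bG$ by Lemma~\ref{lem:loop}. As $\bG$
contains $(G'')^A_F$, the map~\eqref{eq:h} induces a morphism
\begin{equation*}
  h_Y\colon Y_F\lto R_D\bG .
\end{equation*}

We shall examine rational maps on $Y_F$ along a copy of $S$. Over $D$
we have $U_D=P_D\times S_D\times S_D$. Let $\kappa$ be the function
field of the product of the first two factors, and put
\begin{equation*}
  \Omega=\kappa(s_1,s_2).
\end{equation*}
Both fields are linearly disjoint from $M$ over $k_0$. The third factor
gives a dominant morphism $S_\Omega\to Y_F$, hence an inclusion
\begin{equation}
  \label{eq:inclusion}
  F(Y)\subset\Omega(S).
\end{equation}
Over $\kappa$ the generic $T$-torsor is canonically trivial. Thus
$\bG_\Omega=(G'_\kappa)^\natural$, and this group contains
$H_\Omega$. The pull-back of $h_Y$ to $S_\Omega$ is the map
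\begin{equation}
  \label{eq:hY}
  S_\Omega\lto\bG_\Omega\times\bG_\Omega,\qquad
  x\longmapsto\bigl(h(x_0),h(x)\bigr),
\end{equation}
where $x_0\in S(\kappa)$ is the generic point of the second factor.

\subsection{Tits algebras along divisors}
\label{sec:tits}

The twist of $p$ is a homomorphism
$p\colon\bG_\Omega\to\PGO^+(B,\sigma)$, where $B$ is a central simple
$\Omega$-algebra of degree $8$ and $\sigma$ is an orthogonal involution
of trivial discriminant. The \emph{Tits classes} are the Brauer classes
of $B$ and of the two factors of its Clifford algebra. They are the
images, under the three non-zero characters of $\mu$, of the coboundary
in $\Hc^2(\Omega,\mu)$ of the twisting cocycle.

Let $M_0\subset M$ be the biquadratic extension of $k_0$ corresponding
to the quotient $Q/\{\pm1\}$ of $\Gamma$.

\begin{lemma}
  \label{lem:tits}
  Each Tits class has the form $\beta=\beta_0+(s_1,d_1)+(s_2,d_2)$,
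  where $\beta_0\in\Br(\kappa)$ is $2$-torsion and
  $k_0(\sqrt{d_1},\sqrt{d_2})=M_0$.
\end{lemma}

\begin{proof}
  The coboundary is the sum of a class defined over $\kappa$, which
  belongs to $G'_\kappa$, and of the coboundary of the $A$-torsor
  $(s_1,s_2)$. The latter is computed by the sequence of
  $\mathbb F_2[\Gamma]$-modules
  \begin{equation*}
    0\lto\Ld/\Lambda\lto\tfrac12\Lambda/\Lambda
    \lto\tfrac12\Lambda/\Ld\lto0 .
  \end{equation*}
  If $\xi_1,\xi_2$ represent the chosen basis of $A$, it equals
  $(s_1)\cup\partial\xi_1+(s_2)\cup\partial\xi_2$, where $\partial\xi$
  is the homomorphism $Q/\{\pm1\}\to\mu$ sending $q$ to
  $\xi(q^{-1}-1)$. For $q\neq\pm1$ the element $q^{-1}-1$ has norm $2$,
  so right multiplication by it is an isomorphism $A\to\mu$. Hence for
  every non-zero character $\ell$ of $\mu$, the characters
  $\ell\circ\partial\xi_1$ and $\ell\circ\partial\xi_2$ of
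  $Q/\{\pm1\}$ are independent.
\end{proof}

Let $K$ be one of the fields $\kappa$, $\kappa(s_1)$, $\Omega$.
By~\eqref{eq:Xprime} we have $X'_\Gamma=\mu$, and \eqref{eq:pic}
identifies all three groups $\Pic(S_K)$ with $\Hom(\mu,\QQ/\ZZ)$. In
particular they are killed by $2$. Call a prime divisor of $S_K$
\emph{essential} if its class is not zero.

\begin{lemma}
  \label{lem:disjoint}
  If $\fd$ is an essential divisor of $S_K$, its function field
  $K(\fd)$ is linearly disjoint from $M_0$ over $k_0$.
\end{lemma}

\begin{proof}
  Otherwise $K(\fd)$ contains the quadratic extension $K'$ of $K$
  belonging to a subgroup
  $\Delta=\langle q\rangle\times\langle\delta\rangle$, with $q$ of
  order four. Then $\fd$ is the norm of a divisor of $S_{K'}$. But
  $X'_\Delta=\Ld/\Ld(q^{-1}-1)=\mu$, so the restriction
  $\Pic(S_K)\to\Pic(S_{K'})$ is bijective. Its composite with the norm
  is multiplication by $2$, which is zero. So the norm is zero on
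  Picard groups, and $\fd$ is not essential.
\end{proof}

\begin{proposition}
  \label{prop:index}
  If $\fd$ is an essential divisor of $S_\Omega$, every Tits class has
  index divisible by $4$ over $\Omega(\fd)$.
\end{proposition}

\begin{proof}
  Take the closure of $\fd$ in $S$ over the local ring of
  $\kappa(s_1)[s_2]$ at $s_2=0$. Its special fiber is a divisor of
  $S_{\kappa(s_1)}$ with the same class as $\fd$. Some essential
  divisor $\fd'$ therefore occurs in it with odd multiplicity. Let $R'$
  be the function field of $\fd'$. The multiplicity equals
  $\sum_v v(s_2)\,[R_v:R']$, where $v$ runs over the discrete
  valuations of $\Omega(\fd)$ centered at the generic point of $\fd'$,
  and $R_v$ is the residue field \cite[Example~1.2.3]{Fulton}. Hence
  there is such a $v$, trivial on $\kappa(s_1)$, for which $v(s_2)$ and
  $[R_v:R']$ are odd.

  The same argument applied to $\fd'$ gives a valuation $v'$ of $R'$,
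  trivial on $\kappa$, with $v'(s_1)$ odd, whose residue field has odd
  degree over the function field of an essential divisor of
  $S_\kappa$. Write $\beta$ as in Lemma~\ref{lem:tits}. By
  Lemma~\ref{lem:disjoint}, $d_1$ and $d_2$ are independent modulo
  squares in the residue field of $v'$. So $\alpha=\beta_0+(s_1,d_1)$
  has the non-trivial residue $d_1$ at the extension of $v'$ to
  $R'(\sqrt{d_2})$. Thus $\alpha$ is non-zero over that field, and over
  its odd degree extension $R_v(\sqrt{d_2})$. Also $d_2$ is not a
  square in $R_v$.

  Over the completion of $\Omega(\fd)$ at $v$, the class $\alpha$ is
  unramified and $s_2$ is a uniformizer up to a square. The index
  formula of Witt and Nakayama \cite[Theorem~5.15]{JW} gives, over this
  completion,
  \begin{equation*}
    \ind\bigl(\alpha+(s_2,d_2)\bigr)
    =2\,\ind\bigl(\alpha_{R_v(\sqrt{d_2})}\bigr),
  \end{equation*}
  which is divisible by $4$.
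\end{proof}

\section{The divisor class of a rational map}
\label{sec:class}

\subsection{The butterfly of multipliers}
\label{sec:butterfly}

Let $E$ be the pull-back along $p$ of the group $\GO^+(B,\sigma)$ of
proper similitudes, and let $\jmath\colon E\to\Gm$ be the multiplier
$e\mapsto\sigma(e)e$. They form a one-winged butterfly in the sense of
\cite[\S 8.1]{AN2}:
\begin{equation*}
  \xymatrix@R-0.7em{%
    & & \Gm \ar[dl] \ar[dd]^{2}\\
    & E\ar[dl] \ar[dr]^{\jmath} & \\
    \bG_\Omega & & \Gm }
\end{equation*}
It defines a morphism from $\bG_\Omega$ to the Picard stack of
$\mu_2$-torsors. For a field $K\supset\Omega$, the resulting
homomorphism $\bG(K)\to K^\times/K^{\times2}$ is obtained by lifting a
point to $E$ and applying $\jmath$. We call it the multiplier as
well. It is the composite of $p$ with the connecting map of the double
cover $\mathrm O^+(B,\sigma)\to\PGO^+(B,\sigma)$. Over $\bar T$ this
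cover is given by the kernel of a non-zero homomorphism
$\ell\colon\Ld\to\mu\to\ZZ/2$.

Let $W$ be a smooth connected $\Omega$-variety and
$g\colon W\dashrightarrow\bG_\Omega$ a rational map. Lift $g$ to
$E(\Omega(W))$, and let $y\in\Omega(W)^\times$ be the multiplier of the
lift. There is a unique expression
\begin{equation}
  \label{eq:div}
  \dv(y)=2C+C_{\mathrm{odd}},
\end{equation}
where $C_{\mathrm{odd}}$ is a sum of distinct prime divisors.

\begin{definition}
  The \emph{divisor class} of $g$ is $c(g)=[C]\in\Pic(W)$.
\end{definition}

Another lift changes $y$ by a square, so $c(g)$ and $C_{\mathrm{odd}}$
depend only on $g$. If $g$ is regular at a given point, the lift can be
chosen regular there, and then $y$ is a unit at that point. The next
lemma is a familiar step in the study of $R$-equivalence on adjoint
groups; see~\cite{Merkurjev}.

\begin{lemma}
  \label{lem:odd}
  If $\fz$ is a component of $C_{\mathrm{odd}}$, one of the Tits
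  classes vanishes over $\Omega(\fz)$.
\end{lemma}

\begin{proof}
  The completion of $\Omega(W)$ along $\fz$ is isomorphic over $\Omega$
  to $\Omega(\fz)((\eps))$. Over $\Omega(\fz)$ the involution $\sigma$
  is adjoint to a hermitian or skew-hermitian form over a division
  algebra. Let $f$ be the anisotropic part of this form. Over the
  completion, $f(v,v)$ is non-zero and has even valuation for every
  $v\neq0$, as one sees from its leading term. By Witt cancellation
  $f\simeq yf$ over the completion. Since $y$ has odd valuation,
  $f=0$. So $\sigma$ is hyperbolic over $\Omega(\fz)$. For a hyperbolic
  orthogonal involution of degree divisible by $4$, one factor of the
  Clifford algebra is split \cite[(8.31)]{KMRT}.
\end{proof}

\subsection{Restriction to the torus $S$}
\label{sec:restriction}

The class $c(g)$ need not be compatible with arbitrary pull-backs,
because $C_{\mathrm{odd}}$ may acquire multiplicities. The following
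lemma controls them.

\begin{lemma}
  \label{lem:multiplicity}
  Let $\phi\colon W'\to W$ be a morphism of smooth connected
  $\Omega$-varieties. Let $\fz$ be a prime divisor of $W$ not
  containing $\phi(W')$, and let $\beta\in\Br(\Omega)$ vanish over
  $\Omega(\fz)$. Then the multiplicity of any prime divisor $\fd$ in
  $\phi^*\fz$ is divisible by the index of $\beta$ over $\Omega(\fd)$.
\end{lemma}

\begin{proof}
  Let $\Sigma$ be a Severi--Brauer variety of $\beta$. The projection
  $\fz\times\Sigma\to\fz$ has a rational section, whose closure is a
  cycle $\zeta$ with direct image $[\fz]$. The morphism $\phi$ is a
  local complete intersection, and its refined Gysin map commutes with
  proper direct images \cite[Theorem~6.2 and \S 6.6]{Fulton}. So the
  class $\phi^!\zeta$ on $\phi^{-1}(\fz)\times\Sigma$ has direct image
  $\phi^![\fz]=\phi^*\fz$. This equality holds in the top-dimensional
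  Chow group of $\phi^{-1}(\fz)$, hence it is an equality of
  cycles. The multiplicity of $\fd$ is therefore the degree of a
  zero-cycle on $\Sigma_{\Omega(\fd)}$.
\end{proof}

\begin{proposition}
  \label{prop:class}
  The map $c\colon\bG(\Omega(S))\to\Pic(S_\Omega)$ has the following
  properties.
  \begin{enumerate}
  \item\label{it:hom} It is a homomorphism, and it vanishes on
    $\bG(\Omega)$.
  \item\label{it:pull} If $g\colon W\dashrightarrow\bG_\Omega$ is a
    rational map and $\phi\colon S_\Omega\to W$ is a morphism whose
    image meets the domain of $g$, then $c(g\circ\phi)=\phi^*c(g)$.
  \item\label{it:R} It is constant on $R$-equivalence classes.
  \item\label{it:rho} Its value on
    $\rho\colon S_\Omega\to T_\Omega\subset\bG_\Omega$ is not zero.
  \end{enumerate}
\end{proposition}

\begin{proof}
  By Lemma~\ref{lem:odd} and Proposition~\ref{prop:index}, the
  multiplier $y$ of an element $g\in\bG(\Omega(S))$ has even order
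  along every essential divisor. Thus
  \begin{equation}
    \label{eq:c}
    c(g)=\sum_{\fd\ \text{essential}}\frac{v_\fd(y)}{2}\,[\fd],
  \end{equation}
  and~(\ref{it:hom}) follows.

  For~(\ref{it:pull}), choose the lift of $g$ regular at the image of
  the generic point of $S_\Omega$. We can then pull
  back~\eqref{eq:div}, and obtain
  \begin{equation*}
    \dv(\phi^*y)=2\phi^*C+\phi^*C_{\mathrm{odd}} .
  \end{equation*}
  By Lemmas~\ref{lem:odd} and~\ref{lem:multiplicity} and
  Proposition~\ref{prop:index}, every essential divisor occurs in
  $\phi^*C_{\mathrm{odd}}$ with multiplicity divisible by $4$. Since
  $\Pic(S_\Omega)$ is killed by $2$, this term contributes nothing
  to~\eqref{eq:c}.

  For~(\ref{it:R}), apply~(\ref{it:pull}) to
  $W=\mathbb A^1\times S_\Omega$. The sections at $0$ and $1$ induce
  the same map on Picard groups.

  Finally, $\rho$ is a morphism, so for it $C_{\mathrm{odd}}=0$. If
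  $c(\rho)$ were zero, its multiplier would be a square times a unit of
  $S_\Omega$. Such a unit is constant, as $S_\Omega$ is
  anisotropic. The corresponding double cover of $S_\Omega$ would then
  be geometrically disconnected. But this cover is a torus, because
  $\ell\circ p\colon X'\to\ZZ/2$ is onto.
\end{proof}

\subsection{The class of a mean}
\label{sec:class-mean}

Through~\eqref{eq:inclusion}, every $f\in\bG(F(Y))$ has a class
$c(f)\in\Pic(S_\Omega)$.

\begin{proposition}
  \label{prop:nonzero}
  If $\bG$ has an $n$-mean for some odd $n\geq3$, there is an element
  $f\in\bG(F(Y))$ with $c(f)\neq0$.
\end{proposition}

\begin{proof}
  Let $m$ be a mean. By symmetry, its class in
  $\Pic(\bG_\Omega^n)=\Pic(\bG_\Omega)^n$ has the form
  $(L,\dots,L)$. Choose a rational point $(g_1,\dots,g_n)$ in the
  domain of $m$, and apply Proposition~\ref{prop:class} to
  \begin{equation*}
    \phi(x)=(g_1\rho(x),\dots,g_n\rho(x)).
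  \end{equation*}
  By equivariance $m\circ\phi$ is a constant times $\rho$. Hence
  \begin{equation*}
    \rho^*L=n\,\rho^*L=c(m\circ\phi)=c(\rho)\neq0 .
  \end{equation*}

  Since $m$ is invariant under the exchange of its last two variables,
  it descends to a rational map
  $m_D\colon\bG^{n-2}\times R_D\bG\dashrightarrow\bG$ over $F$. For a
  sufficiently general $F$-point $(g,g')$ of the source, the formula
  \begin{equation*}
    f(y)=m_D\bigl(g,\;g'\,h_Y(y)\bigr)
  \end{equation*}
  defines a rational map $Y_F\dashrightarrow\bG$. By~\eqref{eq:hY}, its
  pull-back to $S_\Omega$ is $m\circ\phi'$, where the first $n-1$
  components of $\phi'$ are constant and the last one is a two-sided
  translate of $\rho$. Proposition~\ref{prop:class}~(\ref{it:pull})
  gives $c(f)=\rho^*L$.
\end{proof}

\section{Non-existence of means}
\label{sec:vanishing}

\subsection{A trace computation}
\label{sec:trace}

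A $\Gamma$-equivariant homomorphism from $X$, or from $X'$, to $\Ld$
factors through $p$, because $\delta$ acts trivially on the target. It
commutes with right multiplication by $Q$, and $p$ is onto. So it has
the form
\begin{equation*}
  x\longmapsto b\,p(x)
\end{equation*}
for a unique $b\in\Lambda$, which we call its \emph{coefficient}.

\begin{lemma}
  \label{lem:trace}
  Let $\Delta$ be $1$ or $\langle\delta\rangle$, and let
  $\lambda\in X^\Delta$ and $\chi\in(X^\vee)^\Delta$. The homomorphism
  \begin{equation}
    \label{eq:trace}
    X\lto\Ld,\qquad
    x\longmapsto\sum_{\gamma\in\Gamma/\Delta}
    \chi(\gamma^{-1}x)\,p(\gamma\lambda),
  \end{equation}
  has its coefficient in $4\Lambda$. The same holds for every
  equivariant homomorphism $X\to\Ld$ which factors through a free
  $\ZZ[\Gamma]$-module of finite rank.
\end{lemma}

\begin{proof}
  For $z\in\HH$ we have $\sum_{q\in Q}\Tr(zq)\,q^{-1}=4z$, as one checks
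  on the standard basis. Extend $\chi$ to $\HH\oplus\HH$ and write
  $\chi(x_1,0)=\Tr(yx_1)$. Since $X$ contains $\Lambda\oplus0$, we have
  $y\in\Ld$.

  Let $\Delta=1$. As $x+\delta x=(2p(x),0)$, the sum is
  \begin{equation*}
    \sum_{q\in Q}\Tr\bigl(2y\,p(x)\,q\bigr)\,p(\lambda)\,q^{-1}
    =8\,p(\lambda)\,y\,p(x),
  \end{equation*}
  and $8\,p(\lambda)\,y\in8\,\Ld\Ld=4\Lambda$.

  Let $\Delta=\langle\delta\rangle$. Then $\chi(x)=\Tr(y\,p(x))$.
  By~\eqref{eq:X}, both $y$ and $p(\lambda)$ now lie in $\Lambda$, and
  the coefficient is $4\,p(\lambda)\,y\in4\Lambda$.

  A homomorphism factoring through a free module is a sum of
  homomorphisms~\eqref{eq:trace} with $\Delta=1$, because $p$ is onto.
\end{proof}

\begin{remark}
  This is where the second factor of $G$ is needed. The analogous
  computation for $\PGO^+_8$ alone gives the ideal $2\pi\Lambda$ in
  place of $4\Lambda$, and the argument below then yields no
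  obstruction, in agreement with~\cite{Black}.
\end{remark}

\subsection{Vanishing of the class}
\label{sec:zero}

We remove the poles of a rational map into a torus by dividing by
norms, as in the work of Colliot-Th\'el\`ene and Sansuc~\cite{CTS}.

\begin{proposition}
  \label{prop:zero}
  We have $c(f)=0$ for every $f\in\bG(F(Y))$.
\end{proposition}

\begin{proof}
  The torus $T$ is anisotropic over $k_1(Y)$, and
  $F(Y)=k_1(Y)(s_1,s_2)$. By Lemma~\ref{lem:loop}, $f$ is
  $R$-equivalent to a point of $(G'')^A$ over $k_1(Y)$. By
  Proposition~\ref{prop:class}~(\ref{it:R}) we may therefore assume
  that $f$ is a $T$-equivariant rational map
  \begin{equation*}
    f\colon U=P\times R_DS\dashrightarrow H
  \end{equation*}
  defined over $k_0$. Let $f_0\in H(k_0)$ be one of its values. Then
  $f=t\,f_0$ with $t\in T(k_0(U))$, and $c(f)=c(t)$. If $w'$ is the
  image of $f_0$ in the Weyl group, equivariance reads
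  \begin{equation}
    \label{eq:equiv}
    t(\tau\cdot u)=(1-w')(\tau)\;t(u)\qquad(\tau\in T).
  \end{equation}
  As $f_0$ is rational, $w'$ commutes with $\Gamma$. It has finite
  order and preserves both summands of $\HH\oplus\HH$, so the
  coefficient $a$ of $p\circ w'$ is a unit of $\Lambda$.

  \smallskip\noindent\emph{Removal of poles.}
  Over $M$ we may regard $t$ as an element of $X\otimes M(U)^\times$,
  with divisor $\sum_\fd\lambda_\fd\otimes\fd$. Each $\lambda_\fd$ is
  fixed by the stabilizer $\Delta_\fd\subset\Gamma$ of the prime
  divisor $\fd$ of $U_M$. By~\eqref{eq:equiv} and the connectedness of
  $T$, every $\fd$ which occurs is $T$-stable.

  Suppose $p(\lambda_\fd)\neq0$. Since $Q$ acts freely on
  $\HH\setminus\{0\}$, the group $\Delta=\Delta_\fd$ is $1$ or
  $\langle\delta\rangle$. In both cases $\Pic(U_{M^\Delta})=0$,
  by~\eqref{eq:pic} and~\eqref{eq:Xprime}; here we use that $D$ is
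  linearly disjoint from $M$. So $\fd$ is the divisor of a function
  $\varphi_\fd\in M^\Delta(U)^\times$. By Rosenlicht's lemma,
  \begin{equation*}
    \varphi_\fd(\tau\cdot u)=\chi_\fd(\tau)\,\varphi_\fd(u)
  \end{equation*}
  for some $\chi_\fd\in(X^\vee)^\Delta$. Put
  \begin{equation*}
    t_\fd=\prod_{\gamma\in\Gamma/\Delta}
    \gamma\bigl(\lambda_\fd(\varphi_\fd)\bigr)\in T(k_0(U)),
    \qquad
    t'=t\prod_\fd t_\fd^{-1}.
  \end{equation*}
  The second product is over representatives of the $\Gamma$-orbits of
  divisors with $p(\lambda_\fd)\neq0$. Then $p(t')$ has zero
  divisor. It is thus a morphism $U\to\bar T$, and so the product of a
  constant and a homomorphism $\psi\colon U\to\bar T$ defined over
  $k_0$.

  \smallskip\noindent\emph{The congruence.}
  As $D$ is linearly disjoint from $M$, the restriction of $\psi$ to
  $R_DS$ is the norm $R_DS\to S$ followed by a homomorphism
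  $S\to\bar T$ over $k_0$. Let $b\in\Lambda$ be the coefficient of the
  latter. We compute in two ways the coefficient of the composite of
  $\psi$ with
  \begin{equation*}
    T\lto U,\qquad\tau\longmapsto(\tau,\theta(\tau)).
  \end{equation*}
  The factor $R_DS$ contributes $2b(1-i)$. The factor $P$ contributes
  an element of $4\Lambda$, by Lemma~\ref{lem:trace}. On the other
  hand, this composite describes how $p(t')$ transforms under
  $T$. By~\eqref{eq:equiv}, $p(t)$ transforms with coefficient $1-a$,
  while each $p(t_\fd)$ transforms by a homomorphism of the
  form~\eqref{eq:trace}. Therefore
  \begin{equation*}
    1-a\equiv2b(1-i)\pmod{4\Lambda}.
  \end{equation*}
  In particular $1-a\in2\pi\Lambda$. Non-zero elements of this ideal
  have norm at least $8$, and $1-a$ has norm at most $4$. Hence $a=1$,
  and it follows that $b\in\pi\Lambda$.

  \smallskip\noindent\emph{The classes.}
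  On $S_\Omega$, the map $p(t')$ is a constant times the homomorphism
  with coefficient $b$. Since $b\Ld\subset\Lambda$, this homomorphism
  lifts to the simply connected cover. So the multiplier of $t'$ is
  constant, and $c(t')=0$.

  If $\Delta_\fd=\langle\delta\rangle$, then $p(\lambda_\fd)\in\Lambda$
  by~\eqref{eq:X}. Thus $p(t_\fd)$ lifts to the simply connected cover
  as well, and $c(t_\fd)=0$.

  Suppose $\Delta_\fd=1$. Connecting maps for tori commute with norms,
  so the multiplier of $t_\fd$ is trivial or equal to the norm of
  $\varphi_\fd$ from $M\Omega(S)$ to $\Omega(S)$, according to the
  value of $\ell(p(\lambda_\fd))$. The order of this norm along a prime
  divisor of $S_\Omega$ is a multiple of the order of a decomposition
  group of that divisor in $\Gamma$. For an essential divisor the
  decomposition group maps onto $Q/\{\pm1\}$, by
  Lemma~\ref{lem:disjoint}. The order of the norm is then a multiple of
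  $4$, and \eqref{eq:c} gives $c(t_\fd)=0$.

  Since $c$ is a homomorphism, $c(t)=0$.
\end{proof}

Propositions~\ref{prop:nonzero} and~\ref{prop:zero} together give:

\begin{theorem}
  \label{thm:nomean}
  The anisotropic group $\bG$ has no $n$-mean for any odd $n\geq3$.
  \qed
\end{theorem}

\subsection{Proof of the main theorem}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  The lattice $X$ is even, positive definite, and unimodular of rank
  eight, so it is the $E_8$ lattice. Thus $G$ is the subgroup of the
  split group $E_8$ generated by a split maximal torus and the root
  groups of the roots in $\Lambda\oplus\Lambda$. Its center is
  \begin{equation*}
    Z=(\Ld\oplus\Ld)/X\simeq(\ZZ/2)^2 .
  \end{equation*}
  The roots of $E_8$ which are trivial on $Z$ are exactly those in
  $\Lambda\oplus\Lambda$. The centralizer of a non-trivial element of
  $Z$ has $48+64=112$ roots. It is the subgroup $\HSpin_{16}$ of type
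  $D_8$, and it contains $G$. For either choice of $J$, therefore, $G$
  is the identity component of $J^Z$.

  Twist $J$ by the $G$-torsor defining $\bG$. We obtain an $F$-group
  $\mathbf J$, on which $Z$ acts by conjugation, and $\bG$ is the
  identity component of $\mathbf J^Z$. By Theorem~\ref{thm:nomean} and
  Proposition~\ref{prop:larger}, the group $\mathbf J^\natural$ has a
  non-trivial torsor over $K_0=F_n(z_1,z_2)$, which becomes trivial
  over every extension where $\cP_n$ does. Now $\mathbf J^\natural$ is
  itself the twist of $J$ by a $J$-torsor. The twisting bijection
  $\Hc^1(K_0,\mathbf J^\natural)\simeq\Hc^1(K_0,J)$ turns the trivial
  torsor and this one into two distinct classes
  $\eta,\eta'\in\Hc^1(K_0,J)$. By section~\ref{sec:tuples}, they agree
  over an extension $K_0'$ of degree $n$.

  We claim that $\cP_n$ becomes trivial over a tower of quadratic
  extensions. Since $\Gamma$ is a $2$-group, adjoining $M$ is such a
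  tower, and it splits $\bG$. The obstruction to lifting a $G$-torsor
  to $\Spin_8\times\Spin_8$ lies in $\Hc^2(-,\mu)$. It is killed by
  adjoining square roots, since by Merkurjev's theorem every
  $2$-torsion Brauer class is a sum of quaternion classes
  \cite[Theorem~1.5.8]{GSz}. Further square roots split the two
  quadratic forms attached to a lift. The lift then comes from
  $\Hc^1(-,\mu_2\times\mu_2)$, and two more square roots trivialize
  it. This proves the claim.

  So there is a tower $K_0\subset K_1\subset\dots\subset K_r$ of
  quadratic extensions such that $\eta=\eta'$ over $K_r$. Let $K$ be
  the last field in the tower over which $\eta\neq\eta'$. It is
  finitely generated over $k$. The two classes agree over a quadratic
  extension of $K$, and over $K\otimes_{K_0}K_0'$, which is a field of
  degree $n$ over $K$ because $n$ is odd.
\end{proof}

\section{Commutative coefficients}
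\label{sec:comm}

\subsection{Invariants with traces}
\label{sec:invariants}

One may try to classify torsors by mapping them to cohomology with
commutative coefficients, through a butterfly or through a higher
invariant. Theorem~\ref{thm:main} shows that for $E_8$ all such maps
taken together are insufficient.

\begin{corollary}
  Let $J$ and $K$ be as in Theorem~\ref{thm:main}. The two torsors
  found there have the same image under every natural transformation,
  on field extensions of $k$, from $\Hc^1(-,J)$ to any of the following
  functors:
  \begin{enumerate}
  \item cohomology with values in a Picard stack on the \'etale site of
    $k$-schemes, or more generally hypercohomology, in any degree, of a
    bounded complex of abelian sheaves;
  \item the Witt group of quadratic forms.
  \end{enumerate}
  Moreover, there is no group structure on the set $\Hc^1(K,J)$ for
  which every finite extension $K'/K$ admits a map
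  $\Hc^1(K',J)\to\Hc^1(K,J)$ whose composite with restriction is the
  $[K':K]$-th power.
\end{corollary}

\begin{proof}
  In the first case, taking traces shows that the difference of the two
  images is killed by $2$ and by $n$. In the second, restriction to an
  extension of odd degree is injective by Springer's theorem. A group
  structure as in the last assertion would give $\eta^2=\eta'^2$ and
  $\eta^n=\eta'^n$, hence $\eta=\eta'$.
\end{proof}

\subsection{Remarks on the scope of the result}
\label{sec:scope}

Theorem~\ref{thm:main} compares two $E_8$-torsors with each other. It
does not decide whether a group of type $E_8$ which splits over
extensions of coprime degrees must itself be split. The construction
uses both factors of type $D_4$, so it leaves open the question for the
smaller exceptional groups.

\end{document}
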